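\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\g}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\DG}{\mathrm{DG}}
\newcommand{\DL}{\mathrm{DL}}
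\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ind}{\mathit{ind}}
\newcommand{\obl}{\mathit{obl}}
\newcommand{\md}{\textnormal{-mod}}

\title[Deligne-Lusztig duality for Hamiltonian reductions]{On Deligne-Lusztig duality for Hamiltonian reductions and skein categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Drinfeld-Gaitsgory functor is an equivalence for the derived skein category of every closed oriented surface at generic $q$, for equivariant modules over quantized conical symplectic resolutions, and for equivariant $D$-modules on every smooth affine variety with an action of a connected reductive group. In the last case the functor is a perverse equivalence on holonomic objects, and it defines an involution on the set of all irreducible holonomic modules. The Deligne-Lusztig involution on character sheaves and Kashiwara's involution on canonical bases are special cases.
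\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{The Deligne-Lusztig involution}

The alternating sum of the operators ``parabolic restriction followed by parabolic induction'' sends an irreducible character of a finite reductive group to plus or minus an irreducible character. The same recipe gives involutions on irreducible character sheaves \cite[\S 15]{Lu1} and on irreducible representations of $p$-adic groups \cite{Ze,Au}.

\medskip

Yom Din \cite{YD} found that, for character $D$-modules, this involution is induced by the \emph{Drinfeld-Gaitsgory functor} $\DG$ of the category of conjugation-equivariant $D$-modules. That functor is attached to any compactly generated DG category. However, his proofs that it is invertible and that it permutes irreducibles use the wonderful compactification, exactness of parabolic induction and the decomposition by cuspidal rank. So the question remains: \emph{for which categories is $\DG$ an equivalence, and when does it give an involution on irreducible objects?}

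\subsubsection{The Drinfeld-Gaitsgory functor}

Categories with invertible $\DG$ are called \emph{Gorenstein} in \cite{Ga}, following Drinfeld. A stack whose category of $D$-modules is Gorenstein is, in the quasi-compact case, called \emph{miraculous}. Besides \cite{YD}, the closest earlier results are these:

\begin{itemize}
\item Gaitsgory and Yom Din \cite{GaYo} show that $\DG$ is inverse to the Serre functor for stacks with finitely many points, and for $(\g,K)$-modules with $K$ spherical. They need finite-dimensional $\Hom$-spaces between compact objects.
\item For $p$-adic groups, Bernstein, Bezrukavnikov and Kazhdan \cite{BBK} interpret the Deligne-Lusztig complex as the composite of cohomological duality and Grothendieck duality over the Bernstein center.
\item Chen \cite{Ch} and Beraldo \cite{Be2} study Deligne-Lusztig functors on the two sides of the geometric Langlands correspondence. Bogdanova \cite{Bo} proves miraculous duality on the automorphic side of its quantum Betti version.
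\end{itemize}

\subsubsection{Hamiltonian reductions}

Our answer is that the duality comes from quantum Hamiltonian reduction by a reductive group. Equivariant $D$-modules are one example of such a reduction. Others have no underlying stack on which to do sheaf theory. The main one is the derived skein category of a closed surface, which quantizes the character stack and is the spectral side of the quantum Betti Langlands conjecture.

\medskip

These categories usually have infinite-dimensional $\Hom$-spaces and no useful center. We replace the Bernstein center by the \emph{noncommutative} algebra of invariants, and Grothendieck duality by its rigid dualizing complex.

\subsection{The results of this paper in short}

Let $G$ be a connected reductive group. We consider three kinds of categories $\calC$, defined precisely in \S\ref{ss settings}:

\begin{enumerate}
\item[(I)] $D(G\backslash X)$, for any smooth affine $G$-variety $X$.
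\item[(II)] Strongly $G$-equivariant modules over a quantized conical symplectic resolution. This covers Weyl algebras of arbitrary symplectic representations, and $(\mathfrak h,G)$-modules with fixed infinitesimal character for any semisimple $\mathfrak h\supset\g$, with no sphericity assumption.
\item[(III)] The derived skein category of any closed oriented surface, for $G$ semisimple and $q$ generic.
\end{enumerate}

The results are as follows.

\begin{itemize}
\item (theorem \ref{thm inv}) In all three settings $\DG$ is an equivalence. Its composite with cohomological duality is Grothendieck duality over the algebra of invariants.

\medskip

\item (theorem \ref{thm DL}) In setting (I), let $L$ be \emph{any} irreducible holonomic object. The top cohomology of $\DG(L)$ lies in degree $\dim X-\dim G+d(L)$, where $d(L)$ is the dimension of the image of the singular support of $L$ in $T^*X/\!/G$. It has a unique irreducible quotient $\DL(L)$, and $\DL$ is an involution.

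\medskip

\item (corollary \ref{cor finite}) If $X$ has finitely many orbits, the Serre functor of $D(G\backslash X)$ is $t$-exact up to a shift.

\medskip

\item (corollary \ref{cor char} and proposition \ref{prp quiver}) On character $D$-modules, $\DL$ is Lusztig's involution. On the canonical basis attached to a quiver, it is Kashiwara's involution.
\end{itemize}

We do not prove an analog of theorem \ref{thm DL} in settings (II) and (III).

\subsection{Acknowledgments}

Several ideas below are borrowed. Comparing two dualities is modeled on \cite{BBK}. Theorem \ref{thm criterion} extends to DG algebras the known description of the rigid dualizing complex of a Gorenstein algebra, due to Van den Bergh and Yekutieli \cite{VdB,Ye}. The growth argument in \S\ref{ss gen II} is Bernstein's. Section \ref{sec filt} follows \cite[\S 7]{YD}, with resolution of singularities in place of the wonderful compactification.

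\section{Notations and conventions}

\subsection{Categories}

The ground field $k$ has characteristic zero. Derived categories are regarded as $k$-linear stable presentable $\infty$-categories. The functors $\Hom$ and $\otimes$ are derived, and $\Ext^i=H^i\Hom$. An object is \emph{glued} from a finite list of objects if it is an iterated extension of them.

\subsection{Algebras}

For a DG algebra $\Lambda$ we write $\Lambda\md$ for the derived category of left modules, and $\Lambda^e=\Lambda\otimes\Lambda^{\op}$. ``Noetherian'' means left and right Noetherian. A module over a connective $\Lambda$ is \emph{coherent} if its total cohomology is finitely generated over $H^0\Lambda$.

\medskip

A module $M$ has \emph{finite injective dimension} if there is $c$ with $\Ext^i(N,M)=0$ for all $i>c$ and all coherent $N$ concentrated in degree $0$. In that case every map to $M$ from a coherent module concentrated in degrees $>c$ is zero.

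\medskip

We often use the following standard fact. Over a non-negatively filtered algebra with Noetherian associated graded, and for modules with good filtrations, $\Ext^i(M,M')$ has a filtration whose associated graded is a subquotient of $\Ext^i(\gr M,\gr M')$.

\subsection{Stacks}

For a quotient stack $\calX$ over $\bbC$, we write $D(\calX)$ for the category of $D$-modules and $\bbD$ for Verdier duality. Holonomic objects are assumed coherent, and $K_0(\calX)$ is their Grothendieck group. A morphism is \emph{safe} if the stabilizers of its geometric fibers have unipotent identity components. For such morphisms the renormalized and the ordinary direct images agree \cite[\S 10]{DrGa1}.

\subsection{The group}

Throughout, $G$ is a connected complex reductive group, $\g$ is its Lie algebra and $n=\dim G$. The irreducible representation with highest weight $\lambda$ is $V_\lambda$. The letters $V,W$ denote finite-dimensional representations.

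\section{The Drinfeld-Gaitsgory functor}

This section contains an algebraic criterion for the invertibility of $\DG$.

\subsection{The definition}

For a compactly generated $\calC$, the functor $\DG_\calC$ is given by the dual of the kernel of the identity functor \cite{Ga}, \cite[\S 3.1]{YD}. We only need the case $\calC=\Lambda\md$. For a left module $N$ and a right module $N'$ put
$$\langle N,N'\rangle_\Lambda:=\Hom_{\Lambda^e}(\Lambda,N\otimes_k N').$$
The two unused actions make $\Theta:=\langle\Lambda,\Lambda\rangle_\Lambda$ a bimodule, and $\DG=\Theta\otimes_\Lambda-$. For compact $N$ and $N'$ we have
\begin{equation}\label{eq compact}
N'\otimes_\Lambda\Theta\otimes_\Lambda N\cong\langle N,N'\rangle_\Lambda.
\end{equation}

\subsection{Rigid dualizing complexes}

Let $B$ be an algebra such that $B$ and $B^e$ are Noetherian. A \emph{dualizing complex} is a complex $R$ of $B$-bimodules, coherent and of finite injective dimension on each side, such that $\Hom_B(-,R)$ and $\Hom_{B^{\op}}(-,R)$ are inverse dualities on coherent modules. It is \emph{rigid} if $\langle R,R\rangle_B\cong R$ as bimodules.

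\begin{theorem}[{\cite[Theorem 6.3]{VdB}, \cite[Theorem 6.2, Corollary 6.9]{YZ}, \cite[Chapter 18]{Ye}}]\label{thm VdB}
Let $B$ be filtered, with $\Gamma=\gr B$ connected graded and Noetherian.
\begin{enumerate}
\item Suppose there is $c$ such that, for every finitely generated graded left or right $\Gamma$-module $Y$, each $\Ext^i(k,Y)$ is finite-dimensional and $\varinjlim_r\Ext^i(\Gamma/\Gamma_{\ge r},Y)=0$ for $i>c$. Then $B$ has a rigid dualizing complex $R$.
\item If $\Gamma$ is commutative then (1) applies. Moreover, for a finitely generated $B$-module $N$, the module $\Ext_B^{-s}(N,R)$ vanishes unless $0\le s\le\GK N$, and it has Gelfand-Kirillov dimension at most $s$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem unit}
Let $R$ be a rigid dualizing complex. Then $\langle N,R\rangle_B\cong N$, naturally in the bounded below left module $N$. The same holds with the sides exchanged.
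\end{lemma}

\begin{proof}
Let $N$ be coherent and put $Y=\Hom_B(N,R)$. As $Y$ has a resolution by finitely generated projectives, $N\otimes R\cong\Hom_{B^{\op}}(Y,R\otimes R)$, using the right action on the first factor. Hence
$$\langle N,R\rangle_B\cong\Hom_{B^{\op}}(Y,\langle R,R\rangle_B)\cong\Hom_{B^{\op}}(Y,R)\cong N.$$
For each $a$, the category $(B\md)^{\ge a}$ is the ind-completion of its coherent objects. On it $\langle-,R\rangle_B$ commutes with filtered colimits, because $B^e$ is Noetherian. So the isomorphism extends.
\end{proof}

\subsection{Invertibility}

\begin{theorem}\label{thm criterion}
Let $B$ and $B^e$ be Noetherian, and let $R$ be a rigid dualizing complex over $B$. Let $B\to\Lambda$ be a morphism to a connective DG algebra which is coherent over $B$ on both sides. Suppose that $\Lambda$ has finite injective dimension over itself on both sides. Then $\DG$ is an autoequivalence of $\Lambda\md$, and there is a natural isomorphism of right $B$-modules
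$$\Hom_\Lambda(\DG(N),\Lambda)\cong\Hom_B(N,R).$$
\end{theorem}

\begin{proof}
Consider the $(\Lambda,B)$-bimodule $S:=\Hom_B(\Lambda,R)$ and the $(B,\Lambda)$-bimodule $S':=\Hom_{B^{\op}}(\Lambda,R)$. By adjunction $\Hom_\Lambda(N,S)=\Hom_B(N,R)$, and similarly for $S'$. So both have finite injective dimension over $\Lambda$.

\medskip

\emph{Step 1: $S$ and $S'$ are coherent.} For a bounded below $\Lambda$-module $N$ we have $N\otimes S'\cong\Hom_{B^{\op}}(\Lambda,N\otimes R)$. Two adjunctions and lemma \ref{lem unit} give natural isomorphisms of left $B$-modules
\begin{equation}\label{eq unit}
\langle N,S'\rangle_\Lambda\cong\Hom_{\Lambda\otimes B^{\op}}(\Lambda,N\otimes R)\cong\langle N,R\rangle_B\cong N.
\end{equation}
Symmetrically, $\langle S,N'\rangle_\Lambda\cong N'$ as right $B$-modules. By naturality, $S\cong\langle S,S'\rangle_\Lambda\cong S'$ as $B$-bimodules. Now $S'$ is coherent over $B$ on the left, and $S$ on the right. Hence both are coherent on both sides, and so they are coherent over $\Lambda$. Biduality over $B$ also gives an isomorphism of $B$-bimodules
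\begin{equation}\label{eq EndS}
\Hom_\Lambda(S,S)=\Hom_B(S,R)\cong\Hom_B(S',R)\cong\Lambda.
\end{equation}

\emph{Step 2: $S$ and $S'$ are compact.} Write $N^\vee$ for the $\Lambda$-linear dual of $N$. For every $m$, a coherent module receives a map from a compact one whose cone is coherent and lies in degrees $\le-m$. Since $\Lambda$ is bounded and has finite injective dimension on both sides, it follows that $(-)^\vee$ preserves coherence and that $N^{\vee\vee}\cong N$ for coherent $N$.

Choose such an approximation $Q\to S^\vee$, with cone $Z$. We get a fiber sequence $Z^\vee\to S\to Q^\vee$. Here $Z^\vee$ is coherent and lies in degrees $\ge m-c$, with $c$ independent of $m$. For large $m$ the first map is zero, so $S$ is a retract of $Q^\vee$. The same argument applies to $S'$.

\medskip

\emph{Step 3: $S$ generates $\Lambda\md$.} For coherent $N$, put $N^*:=\Hom_\Lambda(N,S)=\Hom_B(N,R)$. Suppose that $N^*$ lies in degrees $\le a$. Finitely many generators of the $B$-module $H^a(N^*)$ define a map $N\to S^{\oplus r}[a]$. Let $N_1$ be its fiber. By \eqref{eq EndS} the module $S^*$ is connective, so $N_1^*$ lies in degrees $\le a-1$.

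Start from $N=\Lambda$ and iterate. We obtain maps $N_m\to\Lambda$ whose cones are glued from shifts of $S$. As a $B$-module $N_m\cong\Hom_{B^{\op}}(N_m^*,R)$, so $N_m$ lies in degrees $\ge m-c$ for a constant $c$. For large $m$ the map $N_m\to\Lambda$ is therefore zero, and $\Lambda$ is a retract of its cone.

\medskip

\emph{Step 4: Conclusion.} By step 2, \eqref{eq compact}, \eqref{eq unit} and its mirror image,
$$\Theta\otimes_\Lambda S\cong\Lambda,\qquad S'\otimes_\Lambda\Theta\cong\Lambda,$$
as $(\Lambda,B)$-bimodules and as $(B,\Lambda)$-bimodules respectively. Thus $\DG$ sends the compact generator $S$ to the compact generator $\Lambda$, and $S'\otimes_\Lambda\DG(-)$ is restriction to $B$. Consider
$$\Hom_\Lambda(S,S)\xrightarrow{\ \DG\ }\Hom_\Lambda(\Lambda,\Lambda)\xrightarrow{S'\otimes_\Lambda-}\Hom_B(S,S)\longrightarrow\Hom_B(S,R),$$
where the last map is composition with the counit $S\to R$. The composite is the adjunction isomorphism. All three maps are linear for the action of $B$ by precomposition. So, by \eqref{eq EndS}, the first map induces on $H^i$ a split injective endomorphism of the Noetherian $B$-module $H^i\Lambda$. Such an endomorphism is bijective. Hence $\DG$ is an equivalence, and
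$$\Hom_\Lambda(\DG(N),\Lambda)\cong\Hom_\Lambda(N,S)=\Hom_B(N,R).\qedhere$$
\end{proof}

\section{Strongly equivariant modules}

Here we define our categories and check the hypotheses of theorem \ref{thm criterion} for them.

\subsection{The three settings}\label{ss settings}

In each setting we have a semisimple tensor category $\Rep$, algebras $A$ and $F$ in it, a quantum moment map $\mu:F\to A$ and a counit $\epsilon:F\to k$. In (I) and (II) we take $k=\bbC$, $\Rep$ is the category of rational $G$-modules, and $F=U(\g)$.

\begin{enumerate}
\item[(I)] $A=\calD_X$ is the algebra of differential operators on a smooth connected affine $G$-variety $X$.

\item[(II)] $A$ is the algebra of global sections of a filtered quantization of a conical symplectic resolution, as in \cite[\S 2.2]{Lo}. Thus $\gr A$ is a connected graded commutative Gorenstein algebra, with a Poisson bracket of some degree $-\delta<0$. The group $G$ acts rationally on $A$, preserving the filtration. We require that $\mu(\g)\subset A_{\le\delta}$ and that $\xi\in\g$ acts by $[\mu(\xi),-]$.

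\item[(III)] $G$ is semisimple, $k=\bbC(v)$, and $q$ is a positive power of $v$ for which the braiding is defined. The category $\Rep$ consists of the integrable type $1$ modules over $U_q(\g)$ with weights in the character lattice of $G$, and $F$ is the reflection equation algebra. Given a closed connected oriented surface $\Sigma$ of genus $g$, we let $A$ be the internal skein algebra of $\Sigma$ minus a disc \cite{BBJ1,GJS}. As objects of $\Rep$,
$$F=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda,\qquad A=F^{\otimes 2g}.$$
\end{enumerate}

In all cases we write $\Hom_G$ for morphisms in $\Rep$, and we put $B:=A^G=\Hom_G(k,A)$.

\medskip

Let $\calW$, $\calH$ and $\calR$ be the derived categories of modules in $\Rep$ over $A$, $F$ and $k$. The category $\calH$ is monoidal. It is rigid, being generated by the compact dualizable objects $F\otimes W$. It acts on $\calW$ through $\mu$ and on $\calR$ through $\epsilon$, and $F\otimes W$ acts on $\calW$ by $N\mapsto N\otimes W$. The \emph{Hamiltonian reduction} is
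$$\calC:=\calW\otimes_\calH\calR.$$
In (I) and (II) this is the strongly equivariant derived category \cite{Be1}; in particular it is $D(G\backslash X)$ in (I). In (III) the formula is excision for gluing the disc back into $\Sigma$, and $\calC$ is the derived skein category \cite{BBJ2,Bai}.

\subsection{Finiteness}

To treat (III) we degenerate to $q=1$. Put $\calO=\bbC[v]_{(v-1)}$ and $t=v-1$. A bar denotes reduction modulo $t$, and a subscript $k$ denotes inverting $t$.

\begin{lemma}\label{lem deform}
Let $\Gamma$ be a non-negatively graded $\calO$-algebra, with $\Gamma_0=\calO$ and each $\Gamma_j$ free of finite rank. Suppose that $\bar\Gamma$ is commutative and finitely generated. Then, on both sides:
\begin{enumerate}
\item Every graded ideal of $\Gamma$ is finitely generated.
\item For finitely generated graded $Y$, each $\Ext^i_\Gamma(\calO,Y)$ is finite over $\calO$.
\item $\Gamma_k$ satisfies the hypothesis of theorem \ref{thm VdB}(1).
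\item If $\bar\Gamma$ is Gorenstein, then $\Ext^i_{\Gamma_k}(Y,\Gamma_k)=0$ for all finitely generated graded $Y$ and all $i>\dim\bar\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $t$-adic associated graded of $\Gamma$ is the Noetherian ring $\bar\Gamma[t]$, and submodules of each $\Gamma_j$ are $t$-adically closed. This gives (1).

Let $Y,Y'$ be finitely generated graded modules, free over $\calO$. Compute $\Hom_\Gamma(Y,Y')$ using a resolution by finitely generated free modules. In each internal degree $j$ we get a complex of finite free $\calO$-modules, whose reduction computes $\Hom_{\bar\Gamma}(\bar Y,\bar Y')_j$. By Nakayama's lemma,
\begin{equation}\label{eq semicont}
\Ext^i_{\bar\Gamma}(\bar Y,\bar Y')_j=0\ \Longrightarrow\ \Ext^i_\Gamma(Y,Y')_j=0.
\end{equation}
Every finitely generated graded $\Gamma_k$-module has such a lattice, so (4) follows. So does (2) when $Y$ is free over $\calO$. If $tY=0$ then $\Ext^i_\Gamma(\calO,Y)=\Ext^i_{\bar\Gamma}(\bbC,Y)$ is finite-dimensional. A general $Y$ is an iterated extension of modules of these two kinds, which proves (2).

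The first condition in (3) follows from (2). For fixed $i$ and $j$, the space $\Ext^i_{\bar\Gamma}(\bar\Gamma/\bar\Gamma_{\ge r},\bar Y)_j$ stabilizes as $r$ grows, because each $\Ext^l_{\bar\Gamma}(\bbC,\bar Y)$ is finite-dimensional. Its stable value is local cohomology, which vanishes for $i>\dim\bar\Gamma$. Now apply \eqref{eq semicont}.
\end{proof}

\begin{proposition}\label{prp finite}
In each of the three settings:
\begin{enumerate}
\item $A$ is Noetherian and has finite injective dimension on both sides.
\item $B$ and $B^e$ are Noetherian, and $B$ has a rigid dualizing complex $R$.
\item Each $\Hom_G(V,A\otimes W)$ is finitely generated over $B$ on both sides.
\end{enumerate}
\end{proposition}

\begin{proof}
In (I), generate $\calD_X$ by a finite-dimensional $G$-stable space of functions, placed in degree $1$, and a finite-dimensional $G$-stable space of vector fields, placed in a large degree. Commutators of generators then drop in degree. So in (I) and (II) we have a $G$-stable filtration with $\gr A$ connected graded, commutative and finitely generated. Parts (2) and (3) follow from Hilbert's finiteness theorem and theorem \ref{thm VdB}. Part (1) holds because $\calD_X$ has finite global dimension in (I), and because $\gr A$ is Gorenstein in (II).

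\medskip

In (III), filter $F$ and $A$ by placing $V_\lambda^*\otimes V_\lambda$ in degree $\langle\lambda,2\rho^\vee\rangle$. The products are built from braidings and decompositions of tensor products, so they respect these filtrations. They are defined over $\calO$, and the lattices $F_\calO$ and $A_\calO$ reduce to $\bbC[G]$ and $\bbC[G^{2g}]$ \cite{BBJ1,GJS}. Finite free representations over $\calO$ decompose exactly as their reductions do, so isotypic components commute with reduction.

Thus lemma \ref{lem deform} applies to $\Gamma=\gr A_\calO$, to $\Gamma^G$ and to $\Gamma^G\otimes_\calO(\Gamma^G)^{\op}$. This proves (2) and that $A$ is Noetherian. Part (3) follows from Hilbert's theorem and Nakayama's lemma in each degree.

For (1), it remains to see that $\gr\bbC[G]$ is Gorenstein. It is a domain with rational singularities \cite{Po}, so the Rees algebra of $\bbC[G]$ is normal and Cohen-Macaulay. Its spectrum contains $G\times\Gm$ as the complement of a principal prime divisor, so its canonical class is trivial. Hence the Rees algebra is Gorenstein, and so is $\gr\bbC[G]$.
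\end{proof}

\subsection{Induction and the forgetful functor}

\begin{lemma}\label{lem koszul}
The $F$-module $k$ has a finite resolution by direct summands of objects $F\otimes W$. Moreover, $\Hom_F(k,F)\cong k[-n]$ in $\calR$.
\end{lemma}

\begin{proof}
For $F=U(\g)$ use the Chevalley-Eilenberg resolution.

In (III), let $M$ be a finitely generated $F_\calO$-module without $t$-torsion. By lemma \ref{lem deform}(2) for $\gr F_\calO$, each $\Ext^i_{F_\calO}(\calO,M)$ is finite over $\calO$. The derived reduction of $\Hom_{F_\calO}(\calO,M)$ is $\Hom_{\bbC[G]}(\bbC,\bar M)$. This lies in degrees $\le n$, and equals $\bbC[-n]$ for $M=F_\calO$. Apply Nakayama's lemma and invert $t$. We find that $k$ has projective dimension $n$ over the Noetherian ring $F$, and that $\Hom_F(k,F)$ is a line in degree $n$. This line is the trivial representation, as $G$ is semisimple. Equivariant $\Ext$ is the invariant part of $\Ext$, so the bound on the projective dimension also holds equivariantly.
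\end{proof}

The counit gives an $\calH$-linear functor $\epsilon^*:\calH\to\calR$, with right adjoint $\epsilon_*$. By the lemma $\epsilon_*$ preserves compactness, so it has a continuous right adjoint $\epsilon^!$. These adjoints are $\calH$-linear, because $\calH$ is rigid. An $\calH$-linear functor out of $\calH$ is determined by its value on the unit, so the lemma gives $\epsilon^!\cong\epsilon^*[-n]$. Tensoring with $\calW$, we obtain $\ind:\calW\to\calC$ and $\obl:\calC\to\calW$, with adjunctions
\begin{equation}\label{eq adj}
\ind\dashv\obl\dashv\ind[-n].
\end{equation}
The monad $\obl\circ\ind$ is the action of $\epsilon_*k\in\calH$.

\medskip

The objects $P_V:=\ind(A\otimes V)$ are compact generators of $\calC$, and $\Hom(P_V,N)=\Hom_G(V,\obl N)$. The algebra $B$ acts on each $P_V$ by right multiplication on $A$. By lemma \ref{lem koszul}, $\Hom(P_V,P_W)$ is computed by a finite complex in non-positive degrees, whose terms are direct summands of $B$-bimodules $\Hom_G(V,A\otimes W\otimes W')$. By proposition \ref{prp finite}(3),
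\begin{equation}\label{eq coh}
\Hom(P_V,P_W)\text{ is connective, and coherent over $B$ on both sides.}
\end{equation}

In particular, $\calC$ has a $t$-structure for which $\obl$ is $t$-exact. Its heart $\calC^\heartsuit$ consists of the modules over $H^0$ of the monad, that is, of the strongly equivariant $A$-modules. In (I) and (II) these are the modules on which $\g$ acts through $\mu$. In (III) they are the linear presheaves on the skein category of $\Sigma$ \cite{BBJ2,Co,GJS}.

\subsection{A compact generator}

\begin{proposition}\label{prp gen}
There is a representation $V$ such that $\Hom_G(V,N)\ne0$ for every nonzero $N\in\calC^\heartsuit$.
\end{proposition}

\begin{proof}
In (I) this is the main theorem of \cite{BGR}. The other two settings are treated in section \ref{sec gen}. In (III) the statement was conjectured by Gunningham, Jordan and Vazirani; see \cite[Conjecture 6.10]{Bai}.
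\end{proof}

We call such a $V$ \emph{large}. Then $P:=P_V$ is a compact generator, so $\calC\simeq\Lambda\md$ with $\Lambda:=\Hom(P,P)^{\op}$. This equivalence is $t$-exact, and we have a morphism $B\to\Lambda$.

\begin{lemma}\label{lem Gor}
$\Lambda$ has finite injective dimension on both sides.
\end{lemma}

\begin{proof}
For finitely generated $M\in\calW^\heartsuit$, the space $\Ext^i_\calW(M,A\otimes V)$ is the invariant part of $\Ext^i_A(M,A\otimes V)$. By proposition \ref{prp finite}(1) and Baer's criterion, $A\otimes V$ has finite injective dimension in $\calW^\heartsuit$. By \eqref{eq adj},
\begin{equation}\label{eq dual}
\Hom_\calC(N,P)\cong\Hom_\calW(\obl N,A\otimes V)[n].
\end{equation}
As $\obl$ is $t$-exact, this settles the left side.

Right $\Lambda$-modules form the dual category $\calC^\vee$, while $\calW^\vee$ is the derived category of right $A$-modules in $\Rep$. Dualizing \eqref{eq adj} gives $\ind^\vee\dashv\obl^\vee[-n]$, and the right module $\Lambda$ is $\obl^\vee(V^*\otimes A)$. So the same argument applies once $\ind^\vee$ is known to be $t$-exact.

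The multiplicity spaces of $\ind^\vee(N')$ are $N'\otimes_\Lambda\Hom(P,P_W)$. By \eqref{eq coh} there is a map $P^{\oplus r}\to P_W$ which is surjective on $H^0$. It splits, because $\Hom(P_W,-)$ is $t$-exact. Hence each multiplicity space is, naturally in $N'$, a direct summand of $(N')^{\oplus r}$.
\end{proof}

\section{The main results}

We can now state and prove the main theorems. One geometric input is deferred to section \ref{sec filt}.

\subsection{Invertibility}

\begin{theorem}\label{thm inv}
In each of the settings (I), (II) and (III), the functor $\DG:\calC\to\calC$ is an equivalence. For every large $V$ and every $N\in\calC$ there is an isomorphism of right $B$-modules
\begin{equation}\label{eq main}
\Hom_\calC(\DG(N),P_V)\cong\Hom_B\big(\Hom_G(V,\obl N),R\big).
\end{equation}
\end{theorem}

\begin{proof}
Apply theorem \ref{thm criterion}. Its hypotheses are proposition \ref{prp finite}(2), statement \eqref{eq coh} and lemma \ref{lem Gor}.
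\end{proof}

\subsection{Filtration}

For the rest of this section we are in setting (I). Put $\calX=G\backslash X$ and $e=\dim X-n$.

\begin{proposition}\label{prp filt}
The functor $\DG$ is glued from shifts of functors $(p_2)_*p_1^!$, attached to correspondences $\calX\xleftarrow{p_1}\calY\xrightarrow{p_2}\calX$ with $p_2$ safe. It preserves holonomic complexes, and on $K_0(\calX)$ it commutes with $\bbD$.
\end{proposition}

\begin{proof}
See section \ref{sec filt}.
\end{proof}

\begin{corollary}\label{cor square}
On holonomic complexes, $\DG^{-1}\cong\bbD\circ\DG\circ\bbD$. The square of $\DG$ acts trivially on $K_0(\calX)$.
\end{corollary}

\begin{proof}
Since $\Theta$ is invertible, $(\Theta\otimes_\Lambda N)^\vee\cong N^\vee\otimes_\Lambda\Theta^{-1}$. The functor $-\otimes_\Lambda\Theta$ is $\DG_{\calC^\vee}$. Under the Verdier self-duality $\calC^\vee\simeq\calC$, the operation $(-)^\vee$ on coherent objects becomes $\bbD$ \cite[\S 6.1]{Ga}. This gives the first assertion. The second then follows from proposition \ref{prp filt}.
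\end{proof}

\subsection{Deligne-Lusztig involution}

For holonomic $L\in\calC^\heartsuit$, let $d(L)$ be the dimension of the image of its singular support in $T^*X/\!/G$, with $d(0)=-\infty$. It is the maximum of $d$ over the composition factors of $L$, and $d(\bbD L)=d(L)$.

Take a $G$-stable good filtration of $L$, relative to the order filtration. The supports of the isotypic components of $\gr L$ cover the above image, and finitely many of them suffice. Gelfand-Kirillov dimension can be computed from such a filtration \cite{MS}. Therefore
\begin{equation}\label{eq d}
d(L)=\max_V\ \GK_B\Hom_G(V,L).
\end{equation}
The same formula holds for right modules.

\begin{lemma}\label{lem amplitude}
Let $L\in\calC^\heartsuit$ be holonomic. The objects $H^{e+s}(\DG L)$ and $H^{-e-s}(\DG^{-1}L)$ vanish unless $0\le s\le d(L)$, and both satisfy $d\le s$.
\end{lemma}

\begin{proof}
Let $M\in\calC^\heartsuit$ be holonomic. By \eqref{eq dual}, $\Hom(M,P_V)$ is concentrated in degree $e$, where it is a multiplicity space of the dual right module $\Ext^{\dim X}_{\calD_X}(M,\calD_X)$. Hence, by \eqref{eq d},
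$$d(M)=\max_V\ \GK_B\Ext^e(M,P_V).$$
The cohomologies of $\DG L$ are holonomic by proposition \ref{prp filt}. So for every large $V$, \eqref{eq main} gives
$$\Ext^e\big(H^{e+s}(\DG L),P_V\big)\cong\Ext_B^{-s}\big(\Hom_G(V,L),R\big).$$
The assertions for $\DG$ now follow from theorem \ref{thm VdB}(2) and \eqref{eq d}. Those for $\DG^{-1}$ follow by corollary \ref{cor square}.
\end{proof}

In particular, $\DG[e+s]$ induces an autoequivalence of the Serre quotient $\{d\le s\}/\{d<s\}$ of holonomic modules. That is, $\DG$ is a perverse equivalence for the filtration by $d$.

\begin{theorem}\label{thm DL}
Let $X$ be a smooth connected affine $G$-variety, and let $L$ be an irreducible holonomic $G$-equivariant $D$-module on $X$.
\begin{enumerate}
\item The top nonzero cohomology of $\DG(L)$ is in degree $e+d(L)$. It has a unique irreducible quotient, denoted $\DL(L)$.
\item We have $d(\DL(L))=d(L)$. All other composition factors of the cohomologies of $\DG(L)$ have smaller $d$.
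\item We have $\DL(\DL(L))\cong L$ and $\DL(\bbD L)\cong\bbD(\DL(L))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $s=d(L)$. Filter $K_0(\calX)$ by $d$, and let $K_s$ be the $s$-th graded piece. It is free abelian on the irreducibles with $d=s$. By lemma \ref{lem amplitude}, the operators $(-1)^{e+s}\DG^{\pm1}$ act on $K_s$ by
$$[M]\longmapsto[H^{\pm(e+s)}(\DG^{\pm1}M)].$$
These mutually inverse operators preserve the cone of non-negative combinations of basis vectors. Hence they permute the basis. So $H^{e+s}(\DG L)$ has exactly one composition factor with $d=s$, counted with multiplicity. Call it $\DL(L)$. Together with lemma \ref{lem amplitude}, this proves (2) and the first half of (1).

\medskip

Suppose that $H^{e+s}(\DG L)$ has an irreducible quotient $L'$ with $d(L')<s$. We get a nonzero map $\DG L\to L'[-e-s]$, and hence a nonzero map $L\to\DG^{-1}(L')[-e-s]$. By lemma \ref{lem amplitude} the target lies in degrees $\ge s-d(L')>0$, which is absurd. This proves (1).

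\medskip

Part (3) follows from corollary \ref{cor square} and proposition \ref{prp filt}, read in $K_s$.
\end{proof}

\begin{corollary}\label{cor char}
Let $X=G$, with the conjugation action. On irreducible character $D$-modules, $\DL$ is the involution of \cite[\S 15]{Lu1}.
\end{corollary}

\begin{proof}
By \cite[\S 5.4]{YD}, $\DG(L)$ is a shift of the image of $L$ under that involution.
\end{proof}

\begin{corollary}\label{cor finite}
Suppose that $G$ has finitely many orbits on $X$. Then $\DG[e]$ is $t$-exact. Hence the Serre functor of $D(G\backslash X)$ is $t$-exact up to a shift.
\end{corollary}

\begin{proof}
Every finitely generated $L\in\calC^\heartsuit$ is now holonomic. So $\Hom_G(V,L)=\Ext^0(H^0P_V,L)$ is finite-dimensional, and $d(L)\le0$ by \eqref{eq d}. By lemma \ref{lem amplitude} and continuity, $\DG[e]$ and its inverse are $t$-exact. The Serre functor is $\DG^{-1}$ by \cite{GaYo}.
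\end{proof}

\section{The Deligne-Lusztig involution applied to canonical bases}

We compute $\DL$ in an example far from the adjoint quotient.

\subsection{Statement}

Fix a finite quiver without loops and a dimension vector $\nu$. Let $X$ be the space of representations of dimension $\nu$, and let $G=\prod_i GL(\nu_i)$. We recall some facts from \cite{Lu2}.

A word $\mathbf i=(i_1,\dots,i_r)$ of weight $\nu$ gives a self-dual semisimple complex $L_{\mathbf i}$. It is the direct image of the shifted constant sheaf from the variety of representations with a stable complete flag of type $\mathbf i$. The irreducible constituents of the $L_{\mathbf i}$ form the weight $\nu$ part of the \emph{canonical basis} of the positive half of the quantum group, and $L_{\mathbf i}$ represents the monomial $\theta_{i_1}\cdots\theta_{i_r}$. The singular supports of these constituents consist of nilpotent representations of the doubled quiver \cite[\S 13]{Lu2}.

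The anti-automorphism fixing all $\theta_i$ permutes the canonical basis. This permutation is \emph{Kashiwara's involution} \cite{Ka}.

\begin{proposition}\label{prp quiver}
On the canonical basis, $\DL$ is Kashiwara's involution.
\end{proposition}

For an equioriented quiver of type $A$ this is the Zelevinsky involution on multisegments.

\subsection{Proof}

Nilpotent representations lie in the null cone of $T^*X$. So $d(L)=0$ for $L$ in the canonical basis, and $\DG(L)[e]\cong\DL(L)$ by theorem \ref{thm DL}.

\medskip

The word $\mathbf i$ determines a regular cocharacter of the maximal torus $T$, whose only fixed point on $X$ is $0$. Its attracting and repelling correspondences give induction functors $I_\pm:D(T\backslash\mathrm{pt})\to D(G\backslash X)$. Up to shifts, these send the constant sheaf to $L_{\mathbf i}$ and $L_{\mathbf i'}$, where $\mathbf i'$ is the reversed word.

By hyperbolic localization, the right adjoint of $I_\pm$ is, up to a shift, left adjoint to $I_\mp$; see \cite{DrGa2}, and \cite[\S 2]{BH} for stacks. So all iterated adjoints exist. By \cite[Claim 3.1]{YD}, $\DG$ intertwines the right and the left adjoint of such a functor. Thus $\DG\circ I_+\cong I_-\circ\DG$ up to a shift. On $T\backslash\mathrm{pt}$ the functor $\DG$ shifts the constant sheaf, by corollary \ref{cor finite}. Therefore
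$$\DG(L_{\mathbf i})[e]\cong L_{\mathbf i'}[c]$$
for some $c$. The left side is self-dual, because $\DL$ commutes with $\bbD$. Hence $c=0$. So the linear extension of $\DL$ reverses every monomial in the $\theta_i$, and these monomials span. \qed

\section{Proof of proposition \ref{prp gen}}\label{sec gen}

Settings (II) and (III) need separate arguments.

\subsection{Quantized symplectic resolutions}\label{ss gen II}

We use the following result of Losev \cite[Theorems 1.1(2) and 1.3]{Lo}. An algebra $A$ as in (II) has finite length as a bimodule, and every finitely generated $A$-module $M$ satisfies
\begin{equation}\label{eq Bernstein}
2\GK M\ge\GK(A/\operatorname{Ann}M).
\end{equation}
This class of algebras contains the Weyl algebras. It is closed under opposites and, after rescaling filtrations, under tensor products.

\medskip

It suffices to treat irreducible $N\in\calC^\heartsuit$. These are simple $A$-modules, as $G$ is connected. Every primitive ideal is the left annihilator of a composition factor of the bimodule $A$, so there are finitely many of them. We may therefore fix $I=\operatorname{Ann}N$. Put $m=\GK(A/I)$. Let $J\subset\gr(A/I)$ be the ideal generated by the degree $\delta$ symbols of $\mu(\g)$.

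\medskip

\emph{Step 1: We may assume that $\dim\gr(A/I)/J\le m-n$.} Let $E$ be a sum of many copies of a faithful representation of $G':=G\times\Gm$ on which $\Gm$ acts by scaling. The points of $E$ with infinite stabilizer then have codimension at least $\dim G'$. Hence the zero fiber of the moment map of $T^*E$ has codimension at least $\dim G'$, and by homogeneity so does every fiber. Thus the desired inequality holds after replacing $(A,G,I,N)$ by
$$(A\otimes\calD_E,\ G',\ I\otimes\calD_E,\ N\otimes\bbC[E]).$$
The $\Gm$-weight spaces of $\bbC[E]$ are finite-dimensional. So if $N\otimes\bbC[E]$ contains one of finitely many given representations of $G'$, then $N$ contains one of finitely many representations of $G$.

\medskip

\emph{Step 2: A growth estimate.} Let $\mathbf N$ be the direct sum of all irreducibles with annihilator $I$. Let $\pi_\lambda\in\End_\bbC(\mathbf N)$ be the isotypic projectors, and put $E_\lambda=U(\g)\pi_\lambda$. Choose $c>0$ such that the weights of $A_{\le j}$ have norm at most $cj$ for all $j$. Set
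$$\calK_{\le r}:=\sum_{|\lambda|\le cr}A_{\le r}E_\lambda\subset\End_\bbC(\mathbf N).$$
The space $E_\lambda$ consists of the operators $\int f(x)\,x\,dx$, where the integral is over a maximal compact subgroup and $f$ is a matrix coefficient of $V_\lambda^*$. For $a\in A_{\le j}$ and $x\in G$ we have $xa=\sum_l f_l(x)a_lx$, where $a_l\in A_{\le j}$ and the $f_l$ are matrix coefficients of $A_{\le j}$. It follows that
$$A_{\le i}\,\calK_{\le r}\,A_{\le j}\subset\calK_{\le r+i+j}.$$
Since $\mu(\g)E_\lambda\subset E_\lambda$, step 1 gives $\dim A_{\le r}E_\lambda\le O(r^{m-n})(\dim V_\lambda)^2$, uniformly in $\lambda$. By Weyl's dimension formula, $\sum_{|\lambda|\le cr}(\dim V_\lambda)^2=O(r^n)$. Hence $\dim\calK_{\le r}=O(r^m)$.

\medskip

\emph{Step 3: Conclusion.} For a finite set $\Phi$ of dominant weights, put $\calK(\Phi)=\sum_{\lambda\in\Phi}A\pi_\lambda A$. Multiplicities of finitely generated $A^e$-modules are additive and bounded away from zero. So, by step 2, a chain of such bimodules has a bounded number of factors of Gelfand-Kirillov dimension $\ge m$. Thus we can choose $\Phi$ such that
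$$\GK\calK(\Phi')/\calK(\Phi)<m\quad\text{for all finite }\Phi'\supset\Phi.$$

Suppose that $N$ contains no $V_\lambda$ with $\lambda\in\Phi$. Choose $\lambda$ with $\pi_\lambda N\ne0$. The bimodule $M=A\pi_\lambda A\subset\End_\bbC(N)$ is a quotient of $\calK(\Phi\cup\{\lambda\})/\calK(\Phi)$, so $\GK M<m$. By \eqref{eq Bernstein} for $A^e$, it is killed by a nonzero element $\sum_i a_i\otimes b_i$ of $(A/I)^e$. We may take the $a_i$ linearly independent and $b_1\ne0$.

As $N$ is simple, there are $u\in N$ and $y\in A$ such that the vectors $u_i:=\pi_\lambda yb_iu$ satisfy $u_1\ne0$. Then $\sum_i a_ixu_i=0$ for all $x\in A$. Choose a linear functional $\phi$ on $N$ with $\phi(u_1)\ne0$. By Dixmier's lemma and the density theorem, for every $w\in N$ there is $x\in A$ with $xu_i=\phi(u_i)w$ for all $i$. So $\sum_i\phi(u_i)a_i$ kills $N$, which contradicts the independence of the $a_i$. \qed

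\subsection{Skein categories}

Let $N\ne0$ be a presheaf on the skein category of $\Sigma$. Choose $\lambda$ minimal in the dominance order with $\Hom_G(V_\lambda,N)\ne0$. We show that $\lambda$ lies in a finite set which does not depend on $N$.

\medskip

Let $\xi$ be a dominant weight such that $\kappa:=\lambda-2\xi$ is dominant. Place three framed points $x,y,z$ in a disc, colored by $V_\kappa,V_\xi,V_\xi$. The value of $N$ on this object is
$$E=\Hom_G(V_\kappa\otimes V_\xi\otimes V_\xi,N)=\Hom_G(V_\lambda,N)\ne0,$$
because $V_\lambda$ occurs once in the tensor product and all other summands are lower. Framed braids in $\Sigma$ which keep $x$ stationary act on $E$. Those contained in the disc act by scalars, by multiplicity one.

The half twist $\sigma$ exchanging $y$ and $z$, and the framing twists of $y$ and $z$, act by scalars depending only on $\xi$. The full turn $\tau$ of $y$ around $x$, suitably oriented, acts by $q^{2(\kappa,\xi)}$. Indeed, this is the double braiding on $V_{\kappa+\xi}\subset V_\kappa\otimes V_\xi$.

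\medskip

Let $a_j,b_j$, for $1\le j\le g$, move $y$ along standard generators of the fundamental group of the complement of the disc. We use two relations in the surface braid group; see \cite{Bel}.

First, the loop $b_j'$ of $z$ along the curve of $b_j$ has the form $\sigma^{\pm1}b_j\sigma^{\pm1}$. The curves of $a_j$ and $b_j$ cross once, so $[a_j,b_j']$ is conjugate to $\sigma^{\pm2}$. Second, $\prod_j[a_j,b_j]$ takes $y$ once around both $x$ and $z$, so it is conjugate to $(\tau\sigma^2)^{\pm1}$.

For framed braids these relations hold up to powers of the framing twists, with exponents that do not depend on the colors. Since $\sigma$ acts on $E$ by a scalar, the first relation shows that $[a_j,b_j]$ acts by a scalar depending only on $\xi$. By the second relation, so does $\tau$. As $q$ is not a root of unity, we conclude:
$$\text{if $\lambda-2\xi$ is dominant, then $(\lambda,\xi)$ is a constant depending only on $\xi$ and $g$.}$$

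For each fundamental weight $\omega_i$, fix a positive multiple $\xi_i$ in the character lattice. If $\lambda-2\xi_i$ is not dominant, then $\langle\lambda,\alpha_i^\vee\rangle<2\langle\xi_i,\alpha_i^\vee\rangle$. Otherwise $(\lambda,\omega_i)$ is a fixed constant. This again bounds $\langle\lambda,\alpha_i^\vee\rangle$, since $(\omega_l,\omega_i)\ge0$ for all $l$ and $(\omega_i,\omega_i)>0$. As $G$ is semisimple, only finitely many $\lambda$ are possible. \qed

\section{Proof of proposition \ref{prp filt}}\label{sec filt}

The kernel of $\DG$ on $D(\calX)$ is $\Delta_!C$, where $\Delta$ is the diagonal and $C$ is the constant sheaf \cite[Lemma 2.1.3]{GaYo}. We filter it by compactifying $\Delta$.

\subsection{Filtration of the kernel}

Let $G\times G$ act on $G\times X$ by $(g_1,g_2)(g,x)=(g_2gg_1^{-1},g_1x)$. Then $\Delta$ is the quotient by $G\times G$ of the map $(g,x)\mapsto(x,gx)$.

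Choose a faithful representation $E$, and take the closure of $G\times X$ in $\mathbb P(\End E\oplus\bbC)\times X\times X$. Equivariant resolution of singularities gives an equivariant factorization
$$G\times X\xrightarrow{\ j\ }Z\longrightarrow X\times X.$$
Here $Z$ is smooth, the second map is proper, and $j$ is the complement of a simple normal crossings divisor $Z_1\cup\dots\cup Z_r$. Each $Z_a$ is stable, as the group is connected.

For $I\subset\{1,\dots,r\}$, let $i_I:Z_I^\circ\to Z$ be the stratum of points lying on exactly those $Z_a$ with $a\in I$. Let $\sigma_I:Y_I\to Z_I^\circ$ be the $\Gm^I$-torsor of nonzero normal vectors to these $Z_a$.

\begin{lemma}
Up to a shift, $i_I^!j_!C\cong(\sigma_I)_*C$, equivariantly for $G\times G$.
\end{lemma}

\begin{proof}
The divisors define a smooth map $(G\times G)\backslash Z\to\Gm^r\backslash\mathbb A^r$. By base change and the K\"unneth formula, it suffices to treat the origin in $\Gm\backslash\mathbb A^1$. There the contraction principle \cite{DrGa2} gives $i^!j_!C\cong\sigma_!C$, where $\sigma:\mathrm{pt}\to\Gm\backslash\mathrm{pt}$. Finally $\sigma_!C\cong\sigma_*C[-1]$, as in \cite[\S 7.3]{YD}.
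\end{proof}

Put $\calY_I=(G\times G)\backslash Y_I$, with its two projections $p_1,p_2$ to $\calX$. The stratification and the lemma show that $\Delta_!C$ is glued from shifts of the kernels $(p_1,p_2)_*C$.

\subsection{Safety of the correspondences}

\begin{lemma}
The morphism $p_2:\calY_I\to\calX$ is safe.
\end{lemma}

\begin{proof}
Its base change to $X$ is $(G\times1)\backslash Y_I\to X$. So we must show that no subgroup $H\cong\Gm$ of $G\times1$ fixes a point of $Y_I$.

Suppose that $H$ fixes a point over $z\in Z_I^\circ$. Then $H$ fixes $z$ and acts trivially on the normal space to $Z_I^\circ$ at $z$. The fixed locus $Z^H$ is smooth, and its tangent space $(T_zZ)^H$ surjects onto that normal space. Hence, near $z$, the locus $Z^H$ is contained in no $Z_a$, and so it meets $G\times X$. But $G\times1$ acts freely on $G\times X$.
\end{proof}

The stack $\calY_I$ is smooth and $p_2$ is safe. So the projection formula identifies the functor with kernel $(p_1,p_2)_*C$ with a shift of $(p_2)_*p_1^!$. This proves the first assertion of proposition \ref{prp filt}.

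\subsection{Verdier duality on the Grothendieck group}

The remaining assertions follow from the next lemma, which is a form of Laumon's theorem \cite{La}.

\begin{lemma}
The functors $p_1^!$ and $(p_2)_*$ preserve holonomic complexes, and on $K_0$ they commute with $\bbD$.
\end{lemma}

\begin{proof}
Consider schemes first. Let $u$ be the complement of a principal divisor, and let $M$ be a holonomic module on it. The kernel and cokernel of $u_!M\to u_*M$ are the kernel and cokernel of an endomorphism of a module of finite length, namely the unipotent nearby cycles. So $u_!=u_*$ on $K_0$. Equalities in $K_0$ can be checked locally, so by Mayer-Vietoris the same holds for every open embedding. The gluing triangles then give $i^!=i^*$ on $K_0$ for closed embeddings. Proper direct images commute with $\bbD$, and smooth pullbacks do so up to an even shift. Thus all pullbacks and direct images for schemes commute with $\bbD$ on $K_0$.

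\medskip

For the quotient of a scheme by a connected group, $K_0$ embeds in $K_0$ of the scheme. This settles $p_1^!$, and also direct images along locally closed embeddings of such stacks. It reduces the case of $(p_2)_*$ to the safe map $(G\times1)\backslash Y_I\to X$.

Stratify the source by gerbes over schemes. Direct images from the strata generate the category of holonomic complexes, so it remains to treat a safe gerbe. It factors into a gerbe with connected unipotent stabilizers and a gerbe with finite stabilizers. For the first, direct image is an equivalence which commutes with $\bbD$ up to an even shift. For the second, direct image is $t$-exact and commutes with $\bbD$. Both preserve holonomicity.
\end{proof}

\end{document}
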